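# Optimal $C^r$-parameterizations and mild parameterizations in $\mathbb R_{\mathrm{an},\exp}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a bounded $m$-dimensional set definable in $\mathbb R_{\mathrm{an},\exp}$ has a $C^r$-parameterization with $O((\log r)^m)$ charts, uniformly in definable families, and that this order is optimal. The best previous bound was $O(r^m)$, for the smaller class of power-subanalytic sets. We also obtain uniform $C$-mild parameterizations in $\mathbb R_{\mathrm{an},\exp}$ for every $C>0$.

## 1. Introduction

Unless stated otherwise, *definable* means definable with parameters in $\mathbb R_{\mathrm{an},\exp}$. This includes all power-subanalytic sets. Put $I=(0,1)$. Let $X\subset T\times[-1,1]^n$ be a definable family whose fibres $X_t$ have dimension at most $m$.

A *family of charts* is a definable family of maps $\phi_t:I^m\to X_t$, indexed by a definable subset of $T$. By definable choice, it can be extended by constant maps to all $t$ with $X_t\neq\emptyset$. Several families *cover* $X$ if their images cover every $X_t$.

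As in [VH1], a *$C^r$-chart* is a $C^r$ map whose components satisfy $|\partial^\alpha\phi|\le|\alpha|!$ for $|\alpha|\le r$. A smooth chart is *$C$-mild* if, for some $A$, it satisfies $|\partial^\alpha\phi|\le A^{|\alpha|}|\alpha|!^{1+C}$ for all $\alpha$.

### Previous results

Yomdin [Yo] and Gromov [Gr] proved that boundedly many $C^r$-charts suffice for a semialgebraic family. Pila and Wilkie [PW] extended this to all o-minimal structures. The following was known about the dependence on $r$.

- For power-subanalytic families, Cluckers, Pila and Wilkie [CPW] obtained $r^{O(1)}$ charts, and Van Hille [VH1] obtained $O(r^{m^3})$.
- For subanalytic families, Binyamini and Novikov [BN] obtained $O(r^m)$ charts and uniform $2$-mild parameterizations. For semialgebraic sets their constant is polynomial in the degree. Carmon [Ca] extended this $C^r$ bound to analytically generated sharply o-minimal structures.
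- For power-subanalytic families, Van Hille [VH3] later obtained $O(r^m)$ charts, or $O(r^{2m})$ under the stronger condition $|\partial^\alpha\phi|\le1$ used in [CPW]. He also obtained uniform $C$-mild parameterizations for $C>1$. He reached all $C>0$ for curves [VH2] and left this open in higher dimensions.
- A single subanalytic set has a $0$-mild parameterization [JMT], but this is not uniform in families.

For $\mathbb R_{\mathrm{an},\exp}$, I know of no earlier explicit bound in $r$ and no general mild parameterization theorem. A special case is treated in [Pi].

### New results

**Theorem A.** *There is $c=c(X)$ such that, for every integer $r\ge2$ and every $s\in[0,1]$, the family $X$ is covered by at most*
$$c\,(r^{1-s}\log r)^m$$
*families of real analytic charts satisfying $|\partial^\alpha\phi_t|\le(\alpha!)^s$ for $|\alpha|\le r$. In particular, $c(\log r)^m$ families of $C^r$-charts suffice.*

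*If $X$ is definable in one of Miller's structures $\mathbb R^K_{\mathcal F}$, the families can be chosen definable in that structure.*

Here $\mathcal F$ is a Weierstrass system and $K$ is a subfield of its field of exponents [Mi]. These are the structures considered in [CPW, VH1, VH3]. They include the semialgebraic, subanalytic and power-subanalytic structures.

The bound is optimal for all $m$ and $s$, even if the charts need not be definable or analytic.

**Theorem B.** *For each $m\ge1$ there is $c_m>0$ such that the following hold for all $r\ge2$ and $s\in[0,1]$.*

1. *Let $Y_t=\{(x,\,t/x,\,1/(1+x)):t<x<1\}^m$ with $t=4^{-r}$. Covering $Y_t$ by $C^r$ maps $I^m\to Y_t$ with $|\partial^\alpha\phi|\le(|\alpha|!)^s$ for $|\alpha|\le r$ requires at least $c_m(r^{1-s}\log r)^m$ maps.*
2. *The single power-subanalytic set $\{(x,x^{\sqrt2}):0<x<1\}^m$ requires at least $c_m(\log r)^m$ $C^r$-charts.*

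The first part of Theorem A follows from a statement about derivatives of all orders. Write
$$[F]_k=\max_{|\alpha|=k}|\partial^\alpha F|/\alpha!.$$

**Theorem C.** *Let $0<\varepsilon\le1$. There are $N$ and $A$, depending only on $X$ and $\varepsilon$, such that for all $t\in T$ and $\lambda\ge1$ the set $X_t$ is covered by at most $N$ analytic maps $\phi:I^m\to X_t$ with*
$$[\phi]_k\le A^k\Big(\lambda\big(1+\tfrac{\log k}{\lambda}\big)^{1+\varepsilon}\Big)^{k-1}\qquad\text{for all }k\ge1.$$
*The maps depend definably on $(t,\lambda)$.*

Taking $\lambda=1$ gives the following.

**Corollary D.** *The family $X$ is covered by finitely many families of charts with $[\phi_t]_k\le (A(1+\log k)^{1+\varepsilon})^k$ for all $k\ge1$. These charts are $C$-mild for every $C>0$, uniformly in $t$.*

The estimate fails for $\varepsilon=0$; see §6.

**Corollary E.** *If $1\le m<n$ and $H\ge16$, the rational points of $X_t$ of height at most $H$ lie on $O_X((\log\log H)^m)$ algebraic hypersurfaces of degree at most $(\log H)^{m/(n-m)}$.*

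For power-subanalytic families, [CPW, Theorem 2.3.1] gives $(\log H)^{O(1)}$ hypersurfaces of this degree. For subanalytic families the same paper gives $O(1)$. For $\mathbb R_{\mathrm{an},\exp}$, Binyamini, Carmon and Novikov [BCN, Theorem C] recently obtained $(\log H)^{O(1)}$ hypersurfaces of degree $O((\log H)^m)$, and they also treat algebraic points.

Our constants are not effective in $X$. In particular, we do not claim the polynomial dependence on degrees obtained in [BN, Ca].

### Method and cited tools

The class of functions in Theorem C is closed under composition, uniformly in $\lambda$. Therefore the walls of cells, which cause the loss in [VH1], cost nothing. We show that near each ultrafilter, finitely many bounded definable functions of $(x,y)$ can be written as functions in this class of bounded functions of $x$ and *one* further coordinate. Compactness and induction then finish the proof.

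Several ideas are borrowed. Logarithmic scales come from [LR, DS], and the valuation argument for adjoining exponentials comes from [DMM]. Power and flat substitutions were used in [Pi, CPW, BN, VH2]. The lower bounds adapt the hyperbolic obstruction to holomorphic charts in [BN, §1.2].

Besides cell decomposition, we use two known results. A *band* is a set $\{(x,y):x\in B,\ b_0(x)<y<b_1(x)\}$, where $b_0<b_1$ and infinite walls are allowed.

**Fact 1** [DMM, §4]. *Every definable function is given, on the pieces of a finite definable partition, by compositions of $\mathbb R_{\mathrm{an}}$-definable functions, $\exp$ and $\log$.*

**Fact 2** (preparation [Pa, LR, Mi]). *Work in a structure $\mathbb R^K_{\mathcal F}$, for example $\mathbb R_{\mathrm{an}}$ with $K=\mathbb Q$. The common domain of finitely many definable functions $f_i(x,y)$, $y\in\mathbb R$, has a finite definable partition into graphs over the $x$-space and bands. On each band there is a definable $\theta(x)$, with $y-\theta(x)$ nonzero and of constant sign, such that each $f_i$ is zero or has the form*
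$$\pm M_0\,U(M_1,\dots,M_l),\qquad M_j=c_j(x)\,|y-\theta(x)|^{q_j}.$$
*Here $c_j>0$ is definable and $q_j\in K$. The map $(M_1,\dots,M_l)$ has bounded range, and $U$ is analytic and positive near the closure of that range.*

For bounded functions this is [CPW, Proposition 4.4.2], after partitioning by signs. In general, prepare $1/f_i$ where $|f_i|>1$.

## 2. Two estimates

Decreasing $\varepsilon$, assume that it is rational. For $\mu\ge1$ and $\tau\ge0$ put
$$\omega_\mu(\tau)=\mu(1+\tau/\mu)^{1+\varepsilon}.$$
This is increasing in $\tau$. For $\sigma\ge0$ and $C\ge1$,
$$\omega_\mu(\tau+\sigma)\le(1+\sigma)^2\omega_\mu(\tau)\le4e^\sigma\omega_\mu(\tau),\qquad \omega_\mu(C\tau)\le C^2\omega_\mu(\tau).\tag{1}$$

Call $F$ *$(A,\lambda)$-regular at $a$* if it is analytic near $a$ and
$$[F]_k(a)\le A^k\omega_\lambda(\log k)^{k-1}\qquad(k\ge1).$$
A function analytic near a compact set is regular on that set, with $A$ independent of $\lambda$.

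**Lemma 1.** *Let $W\ge1$. Suppose that $F$ at $g(v)$, and the components of $g$ at $v$, satisfy $[\,\cdot\,]_j\le A^jW^{j-1}$ for $1\le j\le k$. Then $[F\circ g]_k(v)\le A'^kW^{k-1}$, where $A'$ depends only on $A$ and the numbers of variables.*

*In particular, a composition of $(A,\lambda)$-regular maps is $(A',\lambda)$-regular, with $A'$ independent of $\lambda$.*

*Proof.* Replace $g$ by $z\mapsto W(g(v+z/W)-g(v))$, and rescale $F$ at $g(v)$ in the same way. This operation commutes with composition, so we may assume that $W=1$ and that the constant terms vanish. Up to order $k$, all the series are then majorized by $\sum_{|\alpha|\ge1}A^{|\alpha|}z^\alpha$. The composition of these majorants is a fixed convergent series, so its coefficients of order $k$ are at most $A'^k$. For the last assertion, take $W=\omega_\lambda(\log k)$. ∎

**Lemma 2.** *Let $\lambda,h\ge1$ and $\delta>0$. Put $\mu=1$ if $h\le\lambda$, and $\mu=\lambda$ otherwise. Suppose that $H$ is holomorphic, with $\operatorname{Re}H\ge h/2$, on the polydisc of centre $a$ and radius $\delta/\omega_\mu(\log h)$. Then $e^{-H}$ is $(A,\lambda)$-regular at $a$, with $A$ depending only on $\delta$.*

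*Proof.* Cauchy's inequality gives
$$[e^{-H}]_k(a)\le\delta^{-k}e^{-h/2}\omega_\mu(\log h)^k.$$
If $h\le\lambda$, then (1) gives $\omega_1(\log h)^k\le(4h)^k\le4^kh\lambda^{k-1}$. This suffices, since $he^{-h/2}\le1$ and $\lambda\le\omega_\lambda(\log k)$.

If $h>\lambda$, then (1) gives both $\omega_\lambda(\log h)\le4h\lambda\le4h^2$ and
$$\omega_\lambda(\log h)\le4\max(1,h/k)\,\omega_\lambda(\log k)\le16e^{h/(4k)}\omega_\lambda(\log k).$$
Use the first bound for one factor and the second for the other $k-1$ factors. The result follows because $h^2e^{-h/4}$ is bounded. ∎

## 3. One controlling coordinate

### Germs

Consider points $\xi=(x,y)$ with $x\in[1,\infty)\times\mathbb R^d$ and $y\in\mathbb R$. The first coordinate of $x$ is called $\lambda$. Fix an ultrafilter $\mathfrak p$ in the Boolean algebra of definable sets of such points.

Let $\mathcal G$ be the ordered field of *germs*: definable functions modulo equality on a member of $\mathfrak p$. Let $R\subset\mathcal G$ be the subfield of germs of functions of $x$ alone. Definable functions can be applied to germs, and $R$ is closed under all of them.

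Write $f\preceq g$ if $|f|\le C|g|$ for some real $C$. Write $f\prec g$ if this holds for every real $C>0$, and $f\asymp g$ if $f\preceq g\preceq f$. For nonzero germs, exactly one of $f\prec g$, $f\asymp g$, $g\prec f$ holds.

A germ is *bounded* if $f\preceq1$, *infinite* otherwise, and a *unit* if $f\asymp1$. A bounded germ has a real limit along $\mathfrak p$.

For $S\subset\mathcal G$, let $S^b$ be its set of bounded elements. Let $\mathcal A(S)$ be the ring of germs $F(a)$, where $a$ is a finite tuple from $S^b$ and $F$ is real analytic near $\lim a$. Then $\mathcal A(\mathcal A(S))=\mathcal A(S)$. In particular, $\mathcal A(S)$ contains the powers and logarithms of its positive units.

An *an-field* is a subfield $E\subset\mathcal G$ closed under all $\mathbb R_{\mathrm{an}}$-definable functions. It contains $\mathcal A(E)$. Write $E\langle z\rangle$ for the an-field generated by $E$ and $z$. We use three further terms:

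- $E$ is *log-closed* if $\log E^{>0}\subset E$.
- A germ $w>0$ is *new over $E$* if $w\not\asymp a$ for all $a\in E$.
- A divisible subgroup $\Gamma\subset E^{>0}$ *monomializes* $E$ if each element of $E^{>0}$ is an element of $\Gamma$ times a unit of $\mathcal A(\Gamma)$.

The group $E^{>0}$ always monomializes $E$. If $\Gamma$ monomializes $E$, then $E^b\subset\mathcal A(\Gamma)$, and $E$ is log-closed as soon as $\log\Gamma\subset E$.

**Lemma 3.**

(a) *If $\Gamma$ monomializes $E$ and $w$ is new over $E$, then $\Gamma'=\Gamma w^{\mathbb Q}$ monomializes $E\langle w\rangle$.*

(b) *Suppose that $z\notin R$ and that no $|z-\theta|$ with $\theta\in R$ is new over $R$. Then $R\langle z\rangle$ is log-closed. Each finite subset of $R\langle z\rangle^b$ lies in $\mathcal A(R\cup\{u\})$ for some unit $u=(z-\theta)/c$ with $\theta,c\in R$.*

*Proof.* Elements of $E\langle z\rangle$ have the form $f(a,z)$, with $a$ a tuple from $E$ and $f$ definable in $\mathbb R_{\mathrm{an}}$. If $z\notin E$, then $(a,z)$ lies in one of the bands of Fact 2. So finitely many such elements have the form given there, with $c_j\in E$ and a common $\theta\in E$.

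(a) Let $\Delta$ consist of the products of an element of $\Gamma'$ and a positive unit of $\mathcal A(\Gamma')$. It is a divisible group containing $E^{>0}$ and $w$, and $\Delta^b\subset\mathcal A(\Gamma')$.

For $\theta\in E$, either $\theta\prec w$ or $w\prec\theta$. Accordingly $|w-\theta|$ equals $w(1-\theta/w)$ or $|\theta|(1-w/\theta)$, and so lies in $\Delta$. Hence all the monomials of Fact 2 lie in $\Delta$, and therefore so does every positive element of $E\langle w\rangle$.

(b) Prepare finitely many elements of $R\langle z\rangle$ with centre $\theta$. Choose $c\in R$ such that $u=(z-\theta)/c$ is a positive unit. Every monomial is then $c'u^q$ with $c'\in R$, and it is bounded exactly when $c'$ is. So each prepared element is an element of $R$ times a positive unit of $\mathcal A(R\cup\{u\})$. Both assertions follow. ∎

### Control

A *presentation* of a germ $f$ over $S$ consists of a finite tuple $a$ from $S^b$, a set $D\in\mathfrak p$, and, for each value of $\lambda$, a real analytic function $F_\lambda$ on an open set, such that
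$$f(\xi)=F_{\lambda(\xi)}(a(\xi))\qquad(\xi\in D).$$
We fix representatives of the germs and shrink $D$ when needed. Presentations are combined by concatenating their tuples.

Let $\mathcal C(S)$ be the set of bounded germs having a presentation in which, for a single real $A$, the function $F_{\lambda(\xi)}$ is $(A,\lambda(\xi))$-regular at $a(\xi)$ for all $\xi\in D$. We say that these germs are *controlled by $S$*. Each is controlled by a finite subset of $S$. Using Lemma 1, we have
$$\mathcal A(S)\subset\mathcal C(S),\qquad\quad S_1^b\subset\mathcal C(S)\ \Longrightarrow\ \mathcal C(S_1)\subset\mathcal C(S).\tag{2}$$

For a germ $P\ge1$, let $\mathcal H_S(P)$ be the set of germs $f$ having a presentation over $S$ with the following property. There is a real $\delta>0$ such that, for all $\xi\in D$, the Taylor series of $F_{\lambda(\xi)}$ at $a(\xi)$ converges on the complex polydisc of radius $\delta/P(\xi)$, and its sum differs from $f(\xi)$ by at most $1$ there.

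By the Schwarz lemma, multiplying the radius by $\eta\le1$ reduces the bound $1$ to $\eta$. Thus $\mathcal H_S(P)$ is a real vector space. It contains all definable functions of $\lambda$, and it is contained in $\mathcal H_S(P')$ when $P\preceq P'$. Taking $\eta=e^{-f(\xi)}/2$ and using $|e^z-1|\le2|z|$ for $|z|\le1$, we get
$$0\le f\in\mathcal H_S(P)\ \Longrightarrow\ e^f\in\mathcal H_S(Pe^f).\tag{3}$$

Call $f$ *tame over $S$* if $f\in\mathcal H_S(\omega_\mu(|f|))$ both for $\mu=1$ and for $\mu=\lambda$. By (1), if $f$ and $g$ are tame and $f,g\preceq f+g$, then $f+g$ is tame.

**Lemma 4.**

(a) *Every element of an an-field $E\supset R$ is tame over $E$.*

(b) *Let $h=\sum_iq_ie^{g_i}\ge1$ be a finite sum, where $q_i\in\mathbb R$, each $g_i$ is tame over $S$, and $1\le e^{g_i}\preceq h$. Then $e^{-h}\in\mathcal C(S)$.*

*Proof.* (a) It suffices to treat $f\in E$ with $f\ge0$. Let $\mu\in\{1,\lambda\}$. Since $\varepsilon$ is rational, $\kappa=(1+f/\mu)^{-\varepsilon}$ belongs to $E^b$. We have $f=G(\kappa)$, where $G(z)=\mu(z^{-1/\varepsilon}-1)$. On the disc $|z-\kappa|\le\kappa/2$,
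$$|G'(z)|\le C_\varepsilon\,\mu\kappa^{-1-1/\varepsilon}=C_\varepsilon\,\omega_\mu(f).$$
Since $1/\omega_\mu(f)\le\kappa$, this gives $f\in\mathcal H_E(\omega_\mu(f))$.

(b) Put $\mu=1$ if $h\le\lambda$ in $\mathcal G$, and $\mu=\lambda$ otherwise. Since $0\le g_i\le\log h+O(1)$, (1) gives $g_i\in\mathcal H_S(\omega_\mu(\log h))$.

Choose a real $\eta\in(0,1)$ with $2\eta\sum|q_i|e^{g_i}\le h/2$. For a small real $\delta$, the holomorphic extensions $G_i$ presenting the $g_i$ vary by at most $\eta$ on the polydisc of radius $\delta/\omega_\mu(\log h)$. There $H=\sum q_ie^{G_i}$ satisfies $|H-h|\le h/2$. Apply Lemma 2 at each $\xi\in D$. ∎

The next lemma shows that adjoining exponentials requires no further controlling coordinates.

**Lemma 5.** *Let $E\supset R$ be a log-closed an-field. Suppose that $y$ is obtained from elements of $E$ by ring operations and $\exp$. Then $\mathcal G^b\subset\mathcal C(E)$.*

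*Proof.* By Zorn's lemma, there is a maximal log-closed an-field $E_1\supset E$ with $E_1^b\subset\mathcal C(E)$. By Fact 1, it suffices to show that $E_1$ is closed under $\exp$.

Suppose that $g\in E_1$ and $w=e^g\notin E_1$. If $w\asymp a$ with $a\in E_1^{>0}$, then $g-\log a\in E_1^b$, so $w=ae^{g-\log a}\in E_1$. Hence $w$ is new over $E_1$. By Lemma 3(a), $E_2=E_1\langle w\rangle$ is monomialized by $\Gamma=E_1^{>0}w^{\mathbb Q}$. Since $\log\Gamma\subset E_1$, the field $E_2$ is log-closed.

Write $\gamma\in\Gamma^b$ as $e^{-h}$ with $h\in E_1$. If $h$ is bounded, then $\gamma\in E_1^b$. Otherwise $h$ is positive and infinite. Then $\log h\in E_1$ is tame over $E_1$ by Lemma 4(a), and $\gamma\in\mathcal C(E_1)$ by Lemma 4(b). By (2),
$$E_2^b\subset\mathcal A(\Gamma)\subset\mathcal C(E_1)\subset\mathcal C(E).$$
This contradicts maximality. ∎

**Proposition 6.** *Suppose that $y\notin R$, and let $\Sigma\subset\mathcal G^b$ be finite. There is $u\in\mathcal G^b$ such that $\Sigma\subset\mathcal C(R\cup\{u\})$ and $y=\psi(x,u)$ for some definable function $\psi$.*

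*Proof.* Put $z_0=y$. Given $z_j\notin R$, choose, if possible, $\theta_j\in R$ such that $w_j=|z_j-\theta_j|$ is new over $R$. Then put $z_{j+1}=\log w_j$, which is again outside $R$. We can recover $y$ from $R$ and any one $z_j$ or $w_j$ by ring operations and $\exp$.

If the construction stops at $z_j$, then Lemmas 3(b) and 5 show that $\Sigma$ is controlled by a finite subset of $R\langle z_j\rangle^b$. Lemma 3(b) and (2) then supply $u$. So assume that the construction never stops.

*Step 1: reduction to monomials.* Let $c\in R^{>0}$. Since $w_{j+1}$ is new over $R$, it cannot cancel against an element of $R$. Thus
$$\log(w_j/c)=(\theta_{j+1}-\log c)\pm w_{j+1}\ \asymp\ |\theta_{j+1}-\log c|+w_{j+1}.\tag{4}$$
The left side is infinite, because $w_j\not\asymp c$. Taking $c=e^{\theta_{j+1}}$ shows that $w_{j+1}$ is infinite. Taking $c=1$ gives $w_{j+1}\preceq\log w_j$. Therefore $w_1\succ w_2\succ\cdots\succ1$.

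Let $\Gamma$ be the group generated by $R^{>0}$ and the rational powers of $w_1,w_2,\dots$. Consider $\gamma=c\prod_{i=j}^lw_i^{q_i}$ with $j\ge1$ and $q_j\ne0$. For some $c'\in R$,
$$\log\gamma=c'+\sum_{i=j}^l\pm q_iw_{i+1}\ \asymp\ |c'|+w_{j+1}.\tag{5}$$
In particular, $\gamma$ is not a unit.

By induction and Lemma 3(a), each $w_l$ is therefore new over $R\langle w_1,\dots,w_{l-1}\rangle$, and $\Gamma$ monomializes $E=\bigcup_lR\langle w_1,\dots,w_l\rangle$. By (5), $E$ is log-closed. Lemma 5 and (2) show that $\Sigma$ is controlled by finitely many $\gamma\in\Gamma^b$.

Choose $l$ so that these involve only $w_1,\dots,w_l$, and put
$$u=1/w_{l+3},\qquad S=R\cup\{u\}.$$
It remains to show that each of these $\gamma$ lies in $\mathcal C(S)$.

*Step 2: $w_1,\dots,w_{l+2}$ are tame over $S$.* The presentation $w_{l+3}=1/u$ shows that $w_{l+3}\in\mathcal H_S(w_{l+3}^2)$. We descend, assuming that $i\ge1$ and $w_{i+1}\in\mathcal H_S(w_{i+1}^2)$.

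Let $\mu\in\{1,\lambda\}$. Put $\sigma=w_i/\mu$ and $\theta=\theta_{i+1}-\log\mu\in R$. By (4) with $c=\mu$, each of $1$, $\theta$ and $w_{i+1}$ is $\preceq\log\sigma$. By Lemma 4(a), $\theta\in\mathcal H_S((1+|\theta|)^2)$. As $\log\mu$ is a function of $\lambda$,
$$\log w_i=\log\mu+\theta\pm w_{i+1}\in\mathcal H_S(\log^2\sigma).$$
By (3), $w_i\in\mathcal H_S(\mu\sigma\log^2\sigma)$. The inequality $\sigma\log^2\sigma\le C_\varepsilon(1+\sigma)^{1+\varepsilon}$ holds for all $\sigma>0$. Hence $w_i\in\mathcal H_S(\omega_\mu(w_i))$, so $w_i$ is tame. The case $\mu=1$ gives $w_i\in\mathcal H_S(w_i^2)$, and the descent continues.

*Step 3: conclusion.* By Step 2, Lemma 4(a) and (4) with $c=1$, the germ $\log w_i=\theta_{i+1}\pm w_{i+1}$ is tame over $S$ for $1\le i\le l+1$.

Let $\gamma$ be one of our bounded monomials. If $\gamma\in R$, there is nothing to prove. Otherwise $h=-\log\gamma$ is positive and infinite. In (5), write
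$$c'=(c'+|c'|+1)-(|c'|+1).$$
This expresses $h$ as a real linear combination of germs that are at least $1$, are $\preceq h$, and have tame logarithms. Lemma 4(b) gives $\gamma\in\mathcal C(S)$. ∎

## 4. Proof of Theorem C and the first part of Theorem A

In the next proposition, $\lambda\ge1$ is the first coordinate of the parameter $t$.

**Proposition 7.** *Let $Z\subset T\times\mathbb R^m$ be definable, and let $f:Z\to\mathbb R^n$ be bounded and definable. There are a constant $A$ and finitely many definable families $\phi_t:I^m\to Z_t$ covering $Z$, such that each map $v\mapsto f(t,\phi_t(v))$ is $(A,\lambda)$-regular on $I^m$.*

*Proof.* We use induction on $m$, the case $m=0$ being trivial. Write points of $Z$ as $(x,y)$, where $y$ is the last coordinate and $x$ includes $t$.

Call a definable $D\subset Z$ *solved* if the conclusion holds for $f|_D$. It suffices to show that every ultrafilter $\mathfrak p$ containing $Z$ contains a solved set. Indeed, if $Z$ were not a finite union of solved sets, their complements in $Z$ would all belong to one ultrafilter.

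If $y\in R$, then $\mathfrak p$ contains a subset of $Z$ that is a graph over the $x$-space. It is solved by induction, after adding a dummy variable.

Otherwise apply Proposition 6 to the components of $f$. We obtain $D\in\mathfrak p$, with $D\subset Z$, on which
$$y=\psi(x,u),\qquad f=F_\lambda(a).$$
Here $u$ and $a$ are bounded on $D$, and each entry of $a$ is either $u$ or a definable function of $x$. Moreover $F_\lambda$ is $(A,\lambda)$-regular at $a$ throughout $D$.

The map $(x,y)\mapsto(x,u)$ is injective on $D$. Decompose its image into cells, and replace $D$ by the preimage that belongs to $\mathfrak p$. The corresponding cell is not a graph, since $y\notin R$. So it is a band
$$\{(x,u):x\in B,\ b_0(x)<u<b_1(x)\}$$
with bounded walls.

Apply the induction hypothesis on $B$ to $b_0$, $b_1$ and the entries of $a$ that depend only on $x$. For each resulting family $\chi_t:I^{m-1}\to B_t$, set
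$$x=(t,\chi_t(v')),\qquad u=(1-v_m)b_0(x)+v_mb_1(x),$$
$$\phi_t(v',v_m)=(\chi_t(v'),\psi(x,u)).$$
These definable families map into $D$ and cover it. By Lemma 1, first $u$ and then $F_\lambda(a)$ are regular functions of $(v',v_m)$, with a constant independent of $t$. So $D$ is solved. ∎

*Proof of Theorem C.* By cell decomposition, $X$ is a finite union of families with fibres $f(t,Z_t)$. Here $Z\subset T\times\mathbb R^{m'}$ with $m'\le m$, and $f$ is bounded and definable. Adjoin $\lambda$ to the parameters, apply Proposition 7, and add dummy variables if $m'<m$. ∎

*Subdivision.* Suppose that a chart satisfies $[\phi]_k\le B^k$ for $1\le k\le r$, where $B\ge1$. Put $Q=\lceil Br^{1-s}\rceil$. Cover $I^m$ by at most $(2Q)^m$ open subcubes of side $1/Q$, and rescale each of them to $I^m$. Since $\alpha!\le r^{|\alpha|}$, the new charts satisfy
$$|\partial^\alpha\phi|\le\alpha!\,r^{-(1-s)|\alpha|}\le(\alpha!)^s\qquad(|\alpha|\le r).$$

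Now take $\lambda=1+\log r$ in Theorem C, with $A\ge1$. For $k\le r$ we have $\omega_\lambda(\log k)\le4\lambda$. Subdivision with $B=4A\lambda$ proves the first part of Theorem A.

## 5. Charts definable in the original structure

In this section, *definable* refers to a fixed structure $\mathbb R^K_{\mathcal F}$. We give a separate construction in which logarithms occur only in the estimates. The constants $A,C,c$ may change from line to line, but they never depend on $r$, $N$, $\nu$ or $t$.

Call an analytic function $g$ on $I^m$ *moderate* if $[g]_k\le A^k$ for $1\le k\le r$. For $N\ge1$, call it *$N$-good* if, pointwise,
$$[g]_k\le(1+|g|)\big(Ae^{|g|/N}\big)^k\qquad(1\le k\le r).$$
This condition gets stronger as $N$ grows. Moderate functions are $N$-good for every $N$, and uniformly bounded $N$-good functions are moderate. We need three rules.

**(G1)** *Let $g=\sum q_ig_i$ with fixed real $q_i$, and suppose $|g_i|\le C(1+|g|)$. If the $g_i$ are $CN$-good, then $g$ is $N$-good.*

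This follows from $e^{|g_i|/(CN)}\le e\cdot e^{|g|/N}$.

**(G2)** *If $\nu\ge1$ and $g\ge-C$ is $2r\nu$-good, then $e^{-g/\nu}$ is moderate.*

At a given point put $\eta=|g|/\nu$. The degree $r$ Taylor polynomial $P$ of $g/\nu$ varies by at most $(1+\eta)/2$ on a polydisc of radius $ce^{-\eta/(2r)}$. There $|e^{-P}|\le Ce^{-\eta/2}$, and Cauchy's inequality gives the claim.

**(G3)** *If $0<u<1$ is moderate, then $[\log u]_k\le(A/u)^k$ for $1\le k\le r$.*

The degree $r$ Taylor polynomial of $u$ varies by at most $u/2$ on a polydisc of radius $cu$. Its logarithm varies by at most $1$ there, and Cauchy's inequality applies again.

**Proposition 8.** *Let $Z\subset T\times\mathbb R^m$ and $f_1,\dots,f_n:Z\to(0,\infty)$ be definable. For all integers $N\ge r\ge2$, the set $Z$ is covered by $O((\log N)^m)$ definable families $I^m\to Z_t$ along which every $\log f_i$ is $N$-good. The constants depend only on $Z$ and the $f_i$.*

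*Proof.* We use induction on $m$, the case $m=0$ being trivial. Apply Fact 2. Graphs are handled by induction. On a band, use $w=|y-\theta(x)|$ as the last coordinate. Each monomial is then either a function of $x$ or of the form $(w/\zeta(x))^q$ with $\zeta>0$ definable.

*Cutting the fibres.* Mark the points $\zeta(x)$, the point $1$, and those endpoints of the fibre that lie in $(0,\infty)$. Partition the base so that the order of the marked points is constant. Cut the fibres at the marked points and at the geometric means of consecutive ones. Apart from graphs, this leaves pieces
$$x\in B,\qquad w=\zeta_0(x)e^{\pm\tau},\qquad0<\tau<\ell(x).$$
Here $\zeta_0$ is a marked point nearest to $w$ on the logarithmic scale. Either $\ell\equiv\infty$, or $e^\ell$ is a definable function. For each marked $\zeta$,
$$\log(w/\zeta)=\pm\tau+\log(\zeta_0/\zeta),\tag{6}$$
and both terms on the right have modulus at most $2|\log(w/\zeta)|$.

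Let $\Phi$ be the following list of functions of $x$: the ratios $\zeta_0/\zeta$, the monomials independent of $w$, and $e^\ell$ if it is finite.

It suffices to make $\tau$ and the logarithms of the members of $\Phi$ all $C_0N$-good, for a large constant $C_0\ge4$. Indeed, (6) and (G1) then make the logarithms of all monomials $(C_0N/2)$-good. By (G2) with $\nu=1$, the bounded monomials are moderate. By Lemma 1, so is each bounded function $\log U(M_1,\dots,M_l)$. Finally, (G1) applies to $\log f_i=\log M_0+\log U$.

*The charts.* Let $2^J$ be the least power of two that is at least $C_0N$. For $\nu=1,2,4,\dots,2^J$, put $(a_\nu,b_\nu)=(1/5,1/2)$, except that $b_1=1$ and $a_{2^J}=0$. The intervals $(a_\nu^\nu,b_\nu^\nu)$ cover $(0,1)$. So the piece is covered by the $J+1$ substitutions
$$e^{-\tau}=u^\nu,\qquad\max(a_\nu,e^{-\ell/\nu})<u<b_\nu.$$

For each $\nu$, the relevant part of $B$ is the union of
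$$\{e^{-\ell}\le a_\nu^\nu\}\quad\text{and}\quad\{a_\nu^\nu<e^{-\ell}<b_\nu^\nu\}.$$
These sets belong to two fixed definable families, with $a_\nu^\nu$ and $b_\nu^\nu$ treated as extra parameters. By induction, each is covered by $O((\log N)^{m-1})$ families along which the logarithms of the members of $\Phi$ are $(2r\cdot2^J)$-good. The constants do not depend on $\nu$.

Along such a family, the lower endpoint for $u$ is either $a_\nu$ throughout or $e^{-\ell/\nu}$ throughout. It is moderate by (G2). Let $u$ interpolate affinely between its two endpoints as $v_m$ runs over $I$. Then $u$ is moderate, and (G3) gives
$$[\tau]_k\le\nu(A/u)^k\qquad(1\le k\le r).$$
By the choice of the intervals, $\nu\le2(1+\tau)$ and $1/u\le5e^{\tau/2^J}$. Thus $\tau$ is $2^J$-good.

The charts are definable because $w=\zeta_0u^{\mp\nu}$. Their number is $O((J+1)(\log N)^{m-1})=O((\log N)^m)$. ∎

To finish the proof of Theorem A, decompose $X$ as in the proof of Theorem C. Apply Proposition 8, with $N=r$, to the functions $2+f_i$. Their logarithms are bounded and $r$-good, hence moderate. By Lemma 1, the $f_i$ are moderate too. Subdivision with $B=O(1)$ gives $O((r^{1-s}\log r)^m)$ families. ∎

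## 6. Lower bounds

*Proof of Theorem B(1).* Fix a chart, a point of $I^m$, a coordinate direction $\partial_i$, and one of the $m$ factors of $Y_t$. Let $P,Q,S$ be the degree $r$ Taylor polynomials, in that direction, of the components $x$, $t/x$ and $1/(1+x)$. Their $k$-th coefficients have modulus at most $k!^{s-1}$.

The polynomials $PQ-t$ and $(1+P)S-1$ contain only terms of degree $k>r$. The corresponding coefficients have modulus at most
$$\sum_{j=0}^k(j!\,(k-j)!)^{s-1}\le2^kk!^{s-1}\le(2e/r^{1-s})^k.$$
Put $\rho=r^{1-s}/(8e)$. On $|z|\le\rho$, both polynomials have modulus at most $\sum_{k>r}4^{-k}<t$. Hence $P$ omits $0$ and $-1$ on this disc.

The sharp form of Landau's theorem [He] implies that a holomorphic function $g$ on the unit disc omitting $0$ and $1$ satisfies
$$|g'(0)|\le2|g(0)|\big(\,|\log|g(0)||+5\big).$$
Apply this to $g(z)=-P(\rho z)$. With $\Lambda(x)=\log(5+\log(1/x))$, we get $|\partial_i\Lambda(x)|\le2/\rho$.

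So $(\Lambda(x_1),\dots,\Lambda(x_m))$ maps the image of each chart into a cube of side $2m/\rho$. It maps $Y_t$ onto a cube of side $\log(1+\tfrac r5\log4)\ge c\log r$. Comparing volumes proves the claim. ∎

*Proof of Theorem B(2).* We may assume that $r$ is large. Define $P$ and $Q$ as above for the components $x$ and $y=x^{\sqrt2}$, and put $L=\log(2/x)$. Then $|P|,|Q|\le2$ on $|z|\le1/2$, and $|P(0)Q(0)|\ge e^{-3L}$.

Since $xy'=\sqrt2\,x'y$, the polynomial $W=PQ'-\sqrt2\,P'Q$ vanishes to order $r$ at $0$. Its $k$-th coefficient is $O(k^2)$, so $|W|\le C2^{-r}$ on $|z|\le1/8$.

By Jensen's formula, $PQ$ has $\nu\le CL$ zeros $a_j$ in $|z|\le1/4$. The quotient $G=PQ/\prod(z-a_j)$ has no zeros there, and satisfies $|G|\le4^{\nu+1}$ and $|G(0)|\ge e^{-3L}$. Harnack's inequality gives $|G|\ge e^{-CL}$ on $|z|\le1/8$. By Chebyshev's bound for monic polynomials, some $\rho\in[1/16,1/8]$ satisfies $\prod|\rho-|a_j||\ge64^{-\nu}$. So $|PQ|\ge e^{-CL}$ on $|z|=\rho$.

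Let $n_P$ and $n_Q$ count the zeros of $P$ and $Q$ inside this circle. Integrating $W/(PQ)$ around it gives
$$|n_Q-\sqrt2\,n_P|\le e^{CL}2^{-r}.$$
Unless $n_P=n_Q=0$, the left side is at least $1/(n_Q+\sqrt2\,n_P)\ge1/(CL)$. Hence there is an absolute $c>0$ such that $P$ has no zeros in $|z|<1/16$ whenever $L\le cr$. In that case, Harnack's inequality for $\log(2/|P|)$ gives $|\partial_i\log L|\le32$.

Thus $\log\min(L,cr)$ varies by at most $32m$ on each chart. Its full range has length $\log r+O(1)$. Compare volumes as before. ∎

*Corollary D fails for $\varepsilon=0$.* Suppose that finitely many charts with $[\phi]_k\le(A(1+\log k))^k$ cover $\{(x,e^{-1/x}):0<x<1\}$. They extend smoothly to $[0,1]$, and one of them reaches the origin at an endpoint. Its second component is flat there. This class of functions is quasianalytic by the Denjoy–Carleman theorem, so that component vanishes identically. This is a contradiction.

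## 7. Proof of Corollary E

We use the determinant method of [BP]. We may assume that $H$ is large. Put $d=\lfloor(\log H)^{m/(n-m)}\rfloor$ and $D=\binom{n+d}{n}$. Let $r$ be the largest integer with $\binom{r-1+m}{m}\le D/2$. Then $r$ is comparable to $d^{n/m}$, and hence to $d\log H$.

Theorem A with $s=1$ gives $O((\log\log H)^m)$ charts. Cover the domain of each by subcubes of side $\delta$.

Up to order $r$, a monomial of degree at most $d$ in the components of a chart is majorized by $\prod_{i\le m}(1-z_i)^{-d}$. So it satisfies $[\,\cdot\,]_r\le2^{md+r}$. On a subcube, it therefore differs from a polynomial of degree less than $r$ by at most
$$\eta=2^{md}(2m\delta)^r.$$
Choose $\delta=\delta(m,n)$ so small that $4D\eta^{1/2}<H^{-nd}$.

Evaluate the $D$ monomials at any $D$ points in the image of one subcube. The resulting matrix is a sum of two matrices. One has rank at most $D/2$ and entries bounded by $2$; the other has entries bounded by $\eta$. Expanding by columns bounds the determinant by $(4D)^D\eta^{D/2}<H^{-ndD}$.

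If the points are rational of height at most $H$, a nonzero determinant has modulus at least $H^{-ndD}$. So all these determinants vanish. The rational points of height at most $H$ in the image of the subcube therefore lie on one hypersurface of degree at most $d$. ∎
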